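\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Sparse Equidistribution of Unipotent Orbits in Quotients of $\PSL(2,\R)$ up to and beyond the Times $n^{4/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
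\maketitle

\begin{abstract}
Let $\Gamma$ be any lattice in $\PSL(2,\R)$ and let $\{u(t)\}$ be the upper triangular unipotent subgroup. We prove that there is $\gamma_0=\gamma_0(\Gamma)>1/3$ such that $\{pu(n^{1+\gamma})\mid n\in\mathbb N\}$ is equidistributed in $\Gamma\backslash\PSL(2,\R)$ for every non-periodic point $p$ and every $0<\gamma<\gamma_0$. This improves theorems of Zheng and Streck for non-uniform lattices, and the range $\gamma<1/13$ of Flaminio, Forni and Tanis for uniform lattices. The proof combines decoupling for the cone with a count of the close returns of the sparse orbit.
\end{abstract}

\section{Introduction}
Let $G=\PSL(2,\R)$, let $\Gamma$ be a lattice in $G$, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. The orbits in $X$ of the unipotent subgroup
$$u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}$$
are well understood: by the theorems of Furstenberg \cite{F} and of Dani and Smillie \cite{DS}, each of them is either periodic or equidistributed. Shah \cite{Sh} asked what happens when an orbit is observed only at the times $n^2$. It is expected that $\{pu(n^{1+\gamma})\}$ is equidistributed for every $\gamma>0$ and every non-periodic point $p$.

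The first result of this kind is due to Venkatesh \cite{V}, who treated uniform lattices and small $\gamma$ depending on the spectral gap. For uniform lattices the range was enlarged to $\gamma<1/26$ by Tanis and Vishe \cite{TV}, and to $\gamma<1/13$ by Flaminio, Forni and Tanis \cite{FFT}. (The last range is quoted as $\gamma<1/12$ in \cite{A}.)

For non-uniform lattices, Zheng \cite{Z} proved equidistribution when $p$ satisfies a Diophantine condition. His range of $\gamma$ depends on the Diophantine type and on the spectral gap, and is at best $\gamma<1/90$. Streck \cite{St} reached all non-periodic points, in a range which depends on the spectral gap and is contained in $\gamma<1/3600$. Kanigowski and Radziwi\l\l\ \cite{KR} proved density, though not equidistribution, for all $\gamma<1$ when $\Gamma$ is non-uniform; see also Andritsch \cite{A}.

In this paper we enlarge the range of equidistribution for both kinds of lattices, with no Diophantine condition.

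\begin{theorem}[Main theorem]\label{main}
Let $\Gamma$ be a lattice in $\PSL(2,\R)$, uniform or not. There is a constant $\gamma_0>1/3$, depending only on $\Gamma$, with the following property. If $0<\gamma<\gamma_0$ and $p\in X$ is not periodic under $\{u(t)\}$, then
$$\frac1N\sum_{n=0}^{N-1}f(pu(n^{1+\gamma}))\to\int_Xf\,d\mu$$
for every bounded continuous function $f$ on $X$.
\end{theorem}

\begin{remark}
The range $0<\gamma\le1/3$ is thus available for every lattice, however small its spectral gap. The excess $\gamma_0-1/3$ given by the proof is very small. It is an absolute constant times $\kappa^7$, where $\kappa$ is the mixing exponent in Theorem \ref{thm:mix}. The case of the squares remains open.
\end{remark}

For subgroups of finite index in the modular group, $\Gamma g$ is periodic exactly when $g(\infty)\in\mathbb Q\cup\{\infty\}$. So we get the following strengthening of \cite[Corollary 1.1]{Z}.

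\begin{corollary}
Suppose that $\Gamma$ has finite index in $\PSL(2,\Z)$, and let $p=\Gamma\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\neq0$ and $a/c$ irrational. Then $\{pu(n^{1+\gamma})\mid n\in\mathbb N\}$ is equidistributed in $X$ for every $0<\gamma\le1/3$.
\end{corollary}

We deduce the main theorem from a comparison between the sparse orbit and the continuous one, which is uniform in the initial point. Here $\|f\|_{\infty,k}$ is the sum of the supremum norms of $f$ and of its Lie derivatives of order at most $k$.

\begin{theorem}\label{thm:compare}
There are $\gamma_0\in(1/3,1)$ and $\delta>0$, depending only on $\Gamma$, such that for $0<\gamma<\gamma_0$, every $p\in X$, every integer $N\ge1$ and every $f\in C^1(X)$,
$$\left|\frac1N\sum_{n=0}^{N-1}f(pu(n^{1+\gamma}))-\frac1N\int_0^Nf(pu(s^{1+\gamma}))\,ds\right|\ll N^{-\delta}\|f\|_{\infty,1}.$$
The implied constant depends only on $\Gamma$ and $\gamma$.
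\end{theorem}

Let us describe the strategy. Up to time $T=N^{1+\gamma}$, the gaps in the sequence $n^{1+\gamma}$ are typically of size $K\approx N^\gamma$. Following Venkatesh \cite{V}, we replace short pieces of the sequence by arithmetic progressions. We give these progressions the length $L\approx T^{1/3}$, and we do not try to control every one of them. Instead we show that the initial points of badly distributed progressions form a set of measure $O(L^{-3/4-\theta})$ for some $\theta>0$. The exponent $3/4$ comes from the decoupling theorem of Bourgain and Demeter \cite{BD}, and $\theta$ comes from mixing. This set is essentially a union of boxes of volume $L^{-3}$, so it holds at most about $L^{9/4-\theta}$ of them. On the other hand, the sparse orbit visits about $N$ different boxes. Hence it mostly avoids the bad set when $T^{3/4-\theta/3}$ is small compared with $N$. The count of boxes can fail if the orbit follows short closed horocycles. In that case we use the curvature of $s^{1+\gamma}$ and oscillatory integrals.

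Several ingredients have precedents. The time change between nearby horocycles is the one used by Ratner \cite{R1}. Thickening an orbit and controlling its close returns is part of the method of \cite{FFT}, and Katz \cite{K} used moment bounds to study the exceptional sets of sparse averages. Decoupling for the directions $(1,t,t^2)$ is familiar from restricted projection theorems such as \cite{GGW}, and projection theorems of this type are applied to unipotent flows in \cite{LMW}. The separate treatment of orbits near closed horocycles goes back to Sarnak and Ubis \cite{SU} and, for this problem, to Streck \cite{St}.

Section 2 collects known results. Section 3 bounds the measure of the bad set, and section 4 counts close returns. In section 5 we estimate sums over blocks of consecutive integers. Theorems \ref{thm:compare} and \ref{main} are proved in section 6, and section 7 gives a rate of equidistribution.

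\section{Prerequisites}
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\ll B\ll A$. The constant $C$ may depend on $\Gamma$, on $\gamma$ and on fixed cutoff functions, but never on a point of $X$. Functions on $X$ are taken to be real. We put $e(t)=e^{2\pi\ii t}$ and $\hat w(t)=\int w(\xi)e(-\xi t)\,d\xi$. The \emph{spectrum} of a bounded function on $\R^k$ is the support of its distributional Fourier transform. The Haar measure on $G$ inducing $\mu$ is denoted by $\vol$. Let
$$a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad v(r)=\begin{pmatrix}1&0\\r&1\end{pmatrix},$$
so that $a(y)u(t)=u(yt)a(y)$ and $v(r)a(y)=a(y)v(yr)$. A factorization of the form $u(t)a(y)v(r)$ is unique when it exists. If $g\in G$ has bottom row $(c,d)$, acts as the M\"obius map $t\mapsto g(t)$, and $ct+d\ne0$, then
\begin{equation}\label{eq:uav}
g\,u(t)=u(g(t))\,a(g'(t))\,v\Big(\frac c{ct+d}\Big),\qquad g'(t)=\frac1{(ct+d)^2}.
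\end{equation}
We compute $\|f\|_{\infty,1}$ with the generators $U,H,V$ of $u(t),a(e^t),v(t)$. They satisfy
\begin{equation}\label{eq:Ad}
\operatorname{Ad}(u(-t))H=H+tU,\qquad\operatorname{Ad}(u(-t))V=V-2tH-t^2U.
\end{equation}

We use two results from dynamics and one from harmonic analysis.

\begin{theorem}[Furstenberg \cite{F}, Dani and Smillie \cite{DS}]\label{thm:DS}
If $p\in X$ is not periodic and $f\in C_c(X)$, then $\frac1T\int_0^Tf(pu(t))\,dt\to\int f\,d\mu$ as $T\to\infty$.
\end{theorem}

\begin{theorem}[Ratner \cite{R2}; for this form see {\cite[Theorem 2.1]{Z}}]\label{thm:mix}
There is $\kappa=\kappa(\Gamma)\in(0,1/2]$ such that for $f_1,f_2\in C^1(X)$ of finite norm,
$$\left|\int f_1(xu(t))f_2(x)\,d\mu(x)-\int f_1\,d\mu\int f_2\,d\mu\right|\ll(1+|t|)^{-\kappa}\|f_1\|_{\infty,1}\|f_2\|_{\infty,1}.$$
\end{theorem}

\begin{theorem}[Bourgain and Demeter {\cite[Theorem 1.2]{BD}}]\label{thm:BD}
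Let $D\ge1$ be an integer. For $1\le i\le D$, let $\Psi_i$ be a Schwartz function on $\R^3$ whose spectrum lies within distance $D^{-2}$ of
$$\Theta_i=\Big\{\xi(1,t,t^2)\ \Big|\ \tfrac12\le|\xi|\le2,\ \tfrac{i-1}D\le t\le\tfrac iD\Big\}.$$
Then for every $\nu>0$,
$$\Big\|\sum_i\Psi_i\Big\|_8^8\ll_\nu D^{1+\nu}\Big(\sum_i\|\Psi_i\|_8^2\Big)^4\le D^{4+\nu}\sum_i\|\Psi_i\|_8^8.$$
\end{theorem}

This is the cited theorem in dimension $3$, with exponent $8$ and thickness $D^{-2}$, after a linear change of variables taking the circular cone to $\xi_0\xi_2=\xi_1^2$. We also need two standard lemmas.

\begin{lemma}\label{lem:vdC}
Let $\varphi$ be a real $C^2$ function on an interval of length at most $M$, with $|\varphi''|\sim\Lambda>0$. Let $\rho$ have supremum and total variation $O(1)$ on this interval. Then for $K>0$,
$$\sum_{m\in\Z,\ |m|\le4K}\left|\int\rho(s)e(ms+\varphi(s))\,ds\right|\ll M\Lambda^{1/2}+\Lambda^{-1/2}+\log(K+2).$$
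\end{lemma}
\begin{proof}
We use van der Corput's derivative tests \cite[Lemmas 4.2 and 4.4]{T}, removing $\rho$ by partial integration. The values of $-\varphi'$ fill an interval of length $O(M\Lambda)$. There are $O(M\Lambda+1)$ integers $m$ within distance $1$ of it, and each contributes $O(\Lambda^{-1/2})$. An integer at distance $\Delta>1$ contributes $O(1/\Delta)$.
\end{proof}

Let $\mathfrak H$ be the upper half plane, with hyperbolic distance $d_{\mathfrak H}$. For each cusp of $\Gamma$ choose $\sigma_j\in G$ taking $\infty$ to that cusp, such that the stabilizer of $\infty$ in $\sigma_j^{-1}\Gamma\sigma_j$ is $\Gamma_\infty=\{u(l)\mid l\in\Z\}$. By Shimizu's lemma, the horoballs $\sigma\sigma_j\{\im z>1\}$, $\sigma\in\Gamma$, are disjoint whenever their base points differ. The complement of their union is compact modulo $\Gamma$.

If $x\in X$ can be written as $x=\Gamma\sigma_jg$ with $\im g(\ii)>1$, we put $\hgt(x)=\im g(\ii)$ and call $g$ a \emph{reduced representative} of $x$. It is unique up to left multiplication by $\Gamma_\infty$. For all other $x$ we put $\hgt(x)=1$. Whenever we work with a reduced representative, we replace $\Gamma$ by $\sigma_j^{-1}\Gamma\sigma_j$, so that $x=\Gamma g$. Only finitely many conjugates of $\Gamma$ arise in this way.

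\begin{lemma}\label{lem:count}
Let $x=\Gamma g$ and $R\ge1$, and let $\|\cdot\|$ be the Euclidean norm on matrices.
\begin{enumerate}
\item If $\hgt(x)\le4$, there are $O(R^2)$ elements $\sigma\in\Gamma$ with $\|g^{-1}\sigma g\|\le R$.
\item If $g$ is reduced, there are $O(R^2)$ elements $\sigma\in\Gamma\setminus\Gamma_\infty$ with $\|g^{-1}\sigma g\|\le R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z=g(\ii)$. Since $2\cosh d_{\mathfrak H}(z,\sigma z)=\|g^{-1}\sigma g\|^2$, the elements in question satisfy $d_{\mathfrak H}(z,\sigma z)\le2\log R$. The first statement follows by comparing areas.

For the second, the geodesic from $z$ to $\sigma z$ meets first the line $\im=1$ and then its image under $\sigma$. It does so within distance $1$ of points $l_1+\ii$ and $\sigma(l_2+\ii)$, with $l_1,l_2\in\Z$. So $\tau=u(-l_1)\sigma u(l_2)\in\Gamma$ satisfies
$$d_{\mathfrak H}(\ii,\tau\ii)\le2\log R-d_{\mathfrak H}(z,l_1+\ii)-d_{\mathfrak H}(z,l_2+\ii)+4.$$
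Counting $\tau$ by area, we find that the number of $\sigma$ is $\ll R^2(\sum_le^{-d_{\mathfrak H}(z,l+\ii)})^2$. The sum is at most $\sum_l2\im z/((l-\operatorname{Re}z)^2+(\im z)^2)\ll1$.
\end{proof}

\section{Large Deviations along Arithmetic Progressions}
We first work with functions which oscillate at unit frequency along the flow. A general function will be decomposed into rescaled functions of this kind in section 6.

\begin{definition}
A function $f\in C^1(X)$ is \emph{admissible} if $\|f\|_{\infty,1}\le1$ and, for every $x\in X$, the spectrum of $t\mapsto f(xu(t))$ lies in $\{1/2\le|\xi|\le2\}$.
\end{definition}

Fix an even smooth function $w:\R\to[0,1]$, supported in $\{1/4<|\xi|<4\}$ and equal to $1$ on $\{1/3\le|\xi|\le3\}$. An admissible $f$ satisfies $f(x)=\int f(xu(t))\hat w(t)\,dt$. As $w(0)=0$, it follows that $\int f\,d\mu=0$.

The next lemma is a form of quantitative multiple mixing (compare \cite{BEG}). We include the usual inductive proof, because we need it with only one isolated time and with $C^1$ norms. Put $\delta_1=1$ and $\delta_k=\kappa\delta_{k-1}/(8k)$ for $k\geq2$.

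\begin{lemma}\label{lem:multi}
Let $1\le k\le8$ and $L,Q\ge1$. Let $t_1,\dots,t_k\in[0,L]$ satisfy $|t_1-t_i|\ge L/Q$ for all $i\ge2$. If $\int f_1\,d\mu=0$, then
$$\left|\int\prod_{i=1}^kf_i(xu(t_i))\,d\mu(x)\right|\ll QL^{-\delta_k}\prod_{i=1}^k\|f_i\|_{\infty,1}.$$
\end{lemma}
\begin{proof}
The case $k=1$ is trivial. Let $k\ge2$, assume that all the norms are at most $1$, and call the integral $\mathcal C$. Put $\tau_i=t_i-t_k$ and $S=L^{\delta_{k-1}/4k}$. For $0\le s\le S$, the substitution $x\mapsto xa(1+s/L)u(-t_k)$ gives
$$\mathcal C=\int f_k(x)\prod_{i<k}f_i\big(xu(\tau_i+s\tau_i/L)\big)\,d\mu(x)+O(S/L).$$
Averaging over $s$ and applying the Cauchy--Schwarz inequality in $x$, we get
$$|\mathcal C|^2\ll\frac1{S^2}\int_0^S\!\!\int_0^S\left|\int\prod_{i<k}F_i(xu(t_i))\,d\mu(x)\right|ds\,ds'+\frac{S^2}{L^2},$$
where $F_i(x)=f_i(xu(s\tau_i/L))f_i(xu(s'\tau_i/L))$. We have $|F_i|\le1$, and $\|F_i\|_{\infty,1}\ll S^2$ by \eqref{eq:Ad}. Since $|\tau_1|\ge L/Q$, Theorem \ref{thm:mix} gives $\int F_1\,d\mu\ll(1+|s-s'|/Q)^{-\kappa}$. Applying the inductive hypothesis to $F_1-\int F_1\,d\mu,F_2,\dots,F_{k-1}$, we obtain
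$$|\mathcal C|^2\ll QS^{2k}L^{-\delta_{k-1}}+(Q/S)^\kappa+(S/L)^2\ll QL^{-2\delta_k}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:eighth}
Let $f$ be admissible and let $\mathcal J$ be a set of $J$ consecutive integers. If $JK\ge1$ and $1\le Q\le J$, then
$$\int\Big|\frac1J\sum_{j\in\mathcal J}f(xu(jK))\Big|^8d\mu(x)\ll Q^{-4}+Q(JK)^{-\delta_8}.$$
\end{lemma}
\begin{proof}
Expand the power as an average over $(j_1,\dots,j_8)\in\mathcal J^8$. If one entry is at distance at least $J/Q$ from the other seven, Lemma \ref{lem:multi} bounds the term by $O(Q(JK)^{-\delta_8})$. Otherwise, the graph joining entries at distance less than $J/Q$ has at most four components. The number of such tuples is $\ll\sum_{r\le4}J^r(J/Q)^{8-r}\ll J^8Q^{-4}$.
\end{proof}

For $L\ge1$ and $z=(z_0,z_1,z_2)\in\R^3$ put
$$b_L(z)=u(z_0)\,a(e^{z_1/L})\,v(-z_2/L^2).$$
On an orbit segment of length $L$, moving the initial point by $b_L(z)$ acts as a quadratic time change.

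\begin{lemma}\label{lem:lin}
If $\|f\|_{\infty,1}\le1$, $x\in X$, $0\le t\le L$ and $z\in\R^3$, then
$$f(xb_L(z)u(t))=f\Big(xu\Big(t+z_0+z_1\frac tL+z_2\frac{t^2}{L^2}\Big)\Big)+O\Big(\frac{(1+|z|)^2}L\Big).$$
\end{lemma}
\begin{proof}
This is trivial for $|z|>L/2$. Otherwise apply \eqref{eq:uav} to $g=b_L(z)$. We have
$$g(t)=z_0+\frac{e^{z_1/L}t}{1-z_2t/L^2}=t+z_0+z_1\frac tL+z_2\frac{t^2}{L^2}+O\Big(\frac{|z|^2}L\Big),$$
and the other two factors are $a(e^{O(|z|/L)})$ and $v(O(|z|/L^2))$.
\end{proof}

We can now prove the main estimate of this section. From here on, $\beta=\delta_8/10$ and $\theta=\beta/20$.

\begin{proposition}\label{prop:dev}
Let $f$ be admissible, let $K>0$, and let $J$ be a positive integer. Suppose that $L=JK\ge1$ and $J\ge L^{1/4-\theta}$. Then the function $A(x)=\frac1J\sum_{j=0}^{J-1}f(xu(jK))$ satisfies
$$\mu\big(\{x\in X\mid|A(x)|>L^{-\theta}\}\big)\ll L^{-3/4-\theta}.$$
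\end{proposition}
\begin{proof}
Call this set $E$. We may assume that $L$ is large. Let $D=\lfloor L^{1/4-\beta}\rfloor$, and for $1\le i\le D$ put
$$\mathcal J_i=\Big\{j\in\Z\ \Big|\ \frac{i-1}D\le\frac jJ<\frac iD\Big\},\qquad A_i(x)=\frac DJ\sum_{j\in\mathcal J_i}f(xu(jK)).$$
Then $A=\frac1D\sum_iA_i$. Since $J/D\ge L^{\beta-\theta}$, we have $J/2D\le|\mathcal J_i|\le2J/D$ and $|\mathcal J_i|K\ge L^{3/4}$. Lemma \ref{lem:eighth} with $Q=L^{\beta-\theta}/2$ gives
\begin{equation}\label{eq:Ai}
\int|A_i|^8d\mu\ll L^{-4\beta+4\theta}+L^{\beta-15\beta/2}\ll L^{-4\beta+4\theta}.
\end{equation}
For $x\in X$ and $z\in\R^3$ define
$$F_i(x,z)=\frac DJ\sum_{j\in\mathcal J_i}f\Big(xu\Big(jK+z_0+z_1\frac jJ+z_2\frac{j^2}{J^2}\Big)\Big).$$
By Lemma \ref{lem:lin} and the inequality $D^4/L\le L^{-4\beta}$,
\begin{equation}\label{eq:Fi}
F_i(x,z)=A_i(xb_L(z))+O\big(L^{-4\beta}(1+|z|/D^2)^2\big).
\end{equation}
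Because $f$ is admissible, the spectrum of $F_i(x,\cdot)$ lies in the set $\Theta_i$ of Theorem \ref{thm:BD}. Fix a Schwartz function $\chi$ on $\R^3$ with spectrum in the unit ball and with $|\chi|\ge1$ on the unit ball. For each $x$, Theorem \ref{thm:BD} applies to the functions $\Psi_i(z)=F_i(x,z)\chi(z/D^2)$.

If $|z|\le D^2$ and $xb_L(z)\in E$, then \eqref{eq:Fi} shows that $|\sum_i\Psi_i(z)|\ge DL^{-\theta}/2$. Chebyshev's inequality and Theorem \ref{thm:BD} with $\nu=\theta$ therefore give
$$\int_{|z|\le D^2}1_E(xb_L(z))\,dz\ll L^{8\theta}D^{-4+\theta}\sum_{i=1}^D\int_{\R^3}|F_i(x,z)|^8|\chi(z/D^2)|^8dz.$$
Now integrate over $x$ and use the invariance of $\mu$. The left side becomes a constant times $D^6\mu(E)$. By \eqref{eq:Ai} and \eqref{eq:Fi}, each of the $D$ integrals on the right becomes $O(D^6L^{-4\beta+4\theta})$. Hence
$$\mu(E)\ll L^{8\theta}D^{-3+\theta}L^{-4\beta+4\theta}\ll L^{-3/4-\beta+13\theta}\le L^{-3/4-\theta}.\qedhere$$
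\end{proof}

\section{Close Returns of the Sparse Orbit}
The following notation is in force in this section and the next. Let $0<\gamma<1$ and $\eta=\theta/90$; note that $\eta<10^{-4}$. Let $N$ be an integer which is large in terms of $\Gamma$ and $\gamma$, and put
\begin{equation}\label{eq:block}
\epsilon=N^{-\eta},\qquad M=\lfloor\epsilon^9N\rfloor,\qquad I=[N,N+M),\qquad I^*=[N-M,N+2M].
\end{equation}
The letters $n,n'$ denote integers. For a parameter $\lambda>0$ put
$$\phi(s)=\lambda s^{1+\gamma},\qquad T=\phi(N),\qquad K=\phi'(N),$$
and assume that
\begin{equation}\label{eq:K}
1/4\le K\le\epsilon^{-1}N^{1/3}.
\end{equation}
All estimates will be uniform in $\lambda$. On $I^*$ we have $\phi'=K(1+O(M/N))$ and $\phi''\sim K/N$. Since $T\sim KN$, it follows from \eqref{eq:K} that
\begin{equation}\label{eq:sizes}
N\ll T\ll\epsilon^{-1}N^{4/3},\qquad T^{2/3}\ll N^{9/10},\qquad K\ll\epsilon^{-3/4}T^{1/4}.
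\end{equation}

When a horocycle makes a deep excursion into a cusp, we shall discard the times near the top of the excursion. This is the purpose of the next definition.

\begin{definition}
A point $x\in X$ is \emph{$\epsilon$-regular} if either $\hgt(x)\le4$, or the bottom row $(c_0,d_0)$ of a reduced representative of $x$ satisfies $|c_0+d_0|\ge\epsilon(c_0^2+d_0^2)^{1/2}$.
\end{definition}

Fix $q=\Gamma g\in X$ such that $qa(T)$ is $\epsilon$-regular, and let $Y=\hgt(qa(T))$. If $Y>4$, we choose $g$ so that $ga(T)$ is reduced, write $(c,d)$ for the bottom row of $g$, and put
$$P=(cT+d)^2,\qquad\Phi(s)=g(\phi(s)),\qquad l_0=4MK/P.$$
In this case $Y=T/(c^2T^2+d^2)$, so regularity gives
\begin{equation}\label{eq:P}
\epsilon^2T\le PY\le2T,\qquad|c|T\le\epsilon^{-1}|cT+d|,\qquad l_0\ll Y.
\end{equation}

\begin{lemma}\label{lem:curv}
Suppose that $Y>4$. Then $1/\Phi'$ is convex on $I^*$, and for $s\in I^*$,
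$$c\phi(s)+d=(cT+d)(1+O(\epsilon)),\qquad\Phi'(s)=\frac KP(1+O(\epsilon)).$$
For $l\in\Z$, define $\psi_l$ on the interval $\{s\in I^*\mid\Phi(s)+l\in\Phi(I^*)\}$ by requiring $\psi_l(s)\in I^*$ and $\Phi(\psi_l(s))=\Phi(s)+l$. This interval is empty unless $|l|\le l_0$, and on it
$$|\psi_l''|\sim\frac{|l|}{NY}.$$
\end{lemma}
\begin{proof}
On $I^*$ we have $\phi(s)-T\ll\epsilon^9T$. With \eqref{eq:P} this gives the estimate for $c\phi+d$. The estimate for $\Phi'=\phi'/(c\phi+d)^2$ follows, and so does the bound on $l$. Put
$$Z(s)=\frac1{\Phi'(s)}=\frac{c^2\lambda s^{2+\gamma}+2cds+d^2\lambda^{-1}s^{-\gamma}}{1+\gamma}.$$
The mixed term is linear in $s$, so no cancellation occurs in the second derivative:
$$Z''(s)=\frac{(2+\gamma)c^2\phi(s)^2+\gamma d^2}{s\phi(s)}\sim\frac1{NY}.$$
In particular $Z$ is convex. Differentiating $\psi_l'(s)=Z(\psi_l(s))/Z(s)$, we get
$$\psi_l''(s)=\frac{Z(\psi_l(s))}{Z(s)^2}\big(Z'(\psi_l(s))-Z'(s)\big).$$
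Since $Z\sim P/K$ and $|\psi_l(s)-s|\sim|l|P/K$, the mean value theorem finishes the proof.
\end{proof}

\begin{proposition}\label{prop:returns}
Suppose that $Y\le T^{1/3}$ and $T^{1/3}\le L\le2T^{1/3}$. Put
$$h_n=u(\phi(n))\,a(\phi'(n)/K),\qquad B=\{b_L(z)\mid|z|\le\epsilon\}.$$
Then there are $O(N\log N)$ triples $(n,n',\sigma)$ with $n,n'\in I$, $\sigma\in g^{-1}\Gamma g$ and $\sigma h_nB\cap h_{n'}B\ne\emptyset$.
\end{proposition}
\begin{proof}
The set $a(L)^{-1}Ba(L)$ lies within $O(1/L)$ of the identity. So every element of $BB^{-1}$ has the form $u(O(1))a(1+O(1/L))v(O(L^{-2}))$. For a triple as in the statement, it follows that
$$\sigma u(\phi(n))=u\big(\phi(n')+O(1)\big)\,a\Big(\frac{\phi'(n')}{\phi'(n)}(1+O(1/L))\Big)\,v(O(L^{-2})).$$
Let $(c_\sigma,d_\sigma)$ be the bottom row of $\sigma$, let $R_\sigma=T|c_\sigma|$, and let $\psi_\sigma=\phi^{-1}\circ\sigma\circ\phi$ where this is defined. Compare the last formula with \eqref{eq:uav}. Using $K\ge1/4$, $L\le N$ and $T/L^2\le L$, we find that
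\begin{equation}\label{eq:return}
\psi_\sigma(n)=n'+O(1),\quad\psi_\sigma'(n)=1+O(1/L),\quad\tfrac12\le|c_\sigma\phi(n)+d_\sigma|\le2,\quad R_\sigma\ll L.
\end{equation}
In particular $n$ and $\sigma$ determine $n'$ up to $O(1)$ choices, and it suffices to count the pairs $(n,\sigma)$. With $t=\phi(n)$, formula \eqref{eq:uav} also shows that
$$a(T)^{-1}\sigma a(T)=u\Big(\frac{\sigma(t)}T\Big)\,a(\sigma'(t))\,v\Big(\frac{Tc_\sigma}{c_\sigma t+d_\sigma}\Big)\,u\Big(-\frac tT\Big)$$
has norm $O(1+R_\sigma)$. Call $\sigma$ \emph{cuspidal} if $Y>4$ and $\sigma\in g^{-1}\Gamma_\infty g$. By Lemma \ref{lem:count}, applied to $ga(T)$, for each $R\ge1$ only $O(R^2)$ non-cuspidal elements with $R_\sigma\le R$ occur in our triples. Let $C$ be a large constant.

\medskip\noindent Case 1: $\sigma$ is non-cuspidal and $R_\sigma\le C$. There are $O(1)$ such elements, and they give $O(N)$ pairs.

\medskip\noindent Case 2: $\sigma$ is non-cuspidal and $R_\sigma>C$. The points $s\in I^*$ with $\frac12\le|c_\sigma\phi(s)+d_\sigma|\le2$ and $\sigma(\phi(s))\in\phi(I^*)$ form at most two intervals, which contain all the relevant $n$. On these intervals $\psi_\sigma'\sim1$, and
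$$\frac{\psi_\sigma''}{\psi_\sigma'}=-\frac{2c_\sigma\phi'}{c_\sigma\phi+d_\sigma}+\frac\gamma s-\frac{\gamma\psi_\sigma'}{\psi_\sigma}.$$
The first term on the right has absolute value $\sim R_\sigma/N$, and the others are $O(1/N)$. So $|\psi_\sigma''|\sim R_\sigma/N$ if $C$ is large enough. The second condition in \eqref{eq:return} then leaves $O(1+N/(LR_\sigma))$ values of $n$. Summing over dyadic ranges $R_\sigma\sim R$ with $1\le R\ll L$, we bound the number of pairs by a constant times
$$\sum_RR^2\Big(1+\frac N{LR}\Big)\ll L^2+N\ll N.$$

\medskip\noindent Case 3: $Y>4$ and $\sigma=g^{-1}u(l)g$. The value $l=0$ gives $O(N)$ pairs. For $l\ne0$ we have $\psi_\sigma=\psi_l$ near $n$. By Lemma \ref{lem:curv} and the second condition in \eqref{eq:return}, the number of pairs is
$$\ll\sum_{1\le l\le l_0}\Big(1+\frac{NY}{Ll}\Big)\ll N\log N,$$
because $l_0\ll Y\le L\le N$.
\end{proof}

\section{Calculations}
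We now estimate sums over the block $I$. The first lemma turns such a sum into an integral.

\begin{lemma}\label{lem:poisson}
Fix an even real function $w_0\in C_c^\infty(\R)$. Let $F\in C^1(\R)$ satisfy $|F|,|F'|\ll1$, and suppose that $w_0=1$ on a neighborhood of the spectrum of $F$. Put $W(s)=\sum_{m\in\Z}w_0(m/K)e(ms)$. Then $\int_I|W|\ll M$ and
$$\sum_{n\in I}F(\phi(n))=\int_IF(\phi(s))W(s)\,ds+O(\epsilon M).$$
\end{lemma}
\begin{proof}
Let $k(s)=K\hat w_0(Ks)$. By Poisson summation $W(s)=\sum_{n\in\Z}k(s-n)$, which gives the first claim. Since $F=F*\hat w_0$,
$$F(\phi(n))=\int_\R F\big(\phi(n)+K(s-n)\big)k(s-n)\,ds.$$
For $n,s\in I$ we have $\phi(n)+K(s-n)=\phi(s)+O(K|s-n|M/N)$. So in this range we may replace the argument of $F$ by $\phi(s)$, at a total cost $O(M^2/N)$. The pairs $(n,s)$ with exactly one member in $I$ contribute $\ll\int(1+|s|)|k(s)|\,ds\ll1$ to either side. Finally, $M^2/N+1\ll\epsilon M$.
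\end{proof}

\begin{proposition}\label{prop:block}
Assume \eqref{eq:K}, and let $qa(T)$ be $\epsilon$-regular. For every admissible $f$,
$$\mathcal S:=\sum_{n\in I}f(qu(\phi(n)))\ll\epsilon M.$$
\end{proposition}
\begin{proof}
We distinguish two cases according to the height $Y$.

\medskip\noindent Case 1: $Y\le T^{1/3}$. Let $J=\lceil T^{1/3}/K\rceil$ and $L=JK$. By \eqref{eq:sizes} we have $T^{1/3}\le L\le2T^{1/3}$ and $N^{1/3}\ll L\ll N^{1/2}$. Moreover
$$L^{-\theta}\ll N^{-\theta/3}=\epsilon^{30},\qquad J\gg\epsilon^{3/4}L^{1/4}.$$
Hence $J\ge L^{1/4-\theta}$, and Proposition \ref{prop:dev} applies. Let $A$ be the average defined there, and let $E=\{|A|>L^{-\theta}\}$. With $h_n$ and $B$ as in Proposition \ref{prop:returns}, put $x_n=qh_n$ and $\rho_n=\phi'(n)/K=1+O(\epsilon)$.

For $n\in I$ and $0\le j<J$, Taylor's formula gives $\phi(n+j)=\phi(n)+j\rho_nK+O(J^2K/N)$. Here $J^2K/N\sim L^2/T\ll\epsilon$. Also $qu(\phi(n)+j\rho_nK)=x_nu(jK)a(\rho_n)^{-1}$. Since $J\ll\epsilon M$, we obtain
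\begin{equation}\label{eq:shift}
\mathcal S=\sum_{n\in I}\frac1J\sum_{j=0}^{J-1}f(qu(\phi(n+j)))+O(J)=\sum_{n\in I}A(x_n)+O(\epsilon M).
\end{equation}
By Lemma \ref{lem:lin}, $A(xb)=A(x)+O(\epsilon)$ for all $x\in X$ and $b\in B$. So for a suitable constant $C$, every member of
$$\mathcal B=\{n\in I\mid|A(x_n)|>C\epsilon\}$$
satisfies $x_nB\subset E$. Define a function $\Omega$ on $X$ by
$$\Omega(\Gamma gy)=\sum_{n\in I}\ \sum_{\sigma\in g^{-1}\Gamma g}1_{\sigma h_nB}(y),\qquad y\in G.$$
Unfolding the integrals and using Proposition \ref{prop:returns}, we get
$$\int_E\Omega\,d\mu\ge|\mathcal B|\vol(B),\qquad\int_X\Omega^2d\mu=\sum_{n,n',\sigma}\vol(\sigma h_nB\cap h_{n'}B)\ll\vol(B)N\log N.$$
We have $\vol(B)\sim\epsilon^3L^{-3}$ and $\mu(E)\ll\epsilon^{30}L^{-3/4}$. Also $L^{9/4}\sim T^{3/4}\ll\epsilon^{-3/4}N$ by \eqref{eq:sizes}. The Cauchy--Schwarz inequality now gives
$$|\mathcal B|^2\ll\frac{\mu(E)}{\vol(B)}N\log N\ll\epsilon^{27}L^{9/4}N\log N\ll\epsilon^{26}N^2.$$
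Thus $|\mathcal B|\ll\epsilon^4M$. Since $|A|\le1$, the desired bound follows from \eqref{eq:shift}.

\medskip\noindent Case 2: $Y>T^{1/3}$. Then $Y>4$, and $P\ll N^{9/10}$ by \eqref{eq:P} and \eqref{eq:sizes}. The function $F_*(y)=f(\Gamma u(y)a(1/P))$ has period $1$ and is bounded by $1$. For $s\in I$, Lemma \ref{lem:curv} and \eqref{eq:P} give
$$g'(\phi(s))=\frac{1+O(\epsilon)}P,\qquad\frac c{c\phi(s)+d}\ll\frac1{\epsilon T}\ll\epsilon.$$
So $f(qu(\phi(s)))=F_*(\Phi(s))+O(\epsilon)$ by \eqref{eq:uav}. Let $\rho=(P/K)\Phi'$. By Lemma \ref{lem:curv}, $\rho=1+O(\epsilon)$ and $1/\rho$ is convex, so $\rho$ has total variation $O(1)$ on $I$. Lemma \ref{lem:poisson}, with $F(t)=f(qu(t))$ and $w_0=w$, yields
$$\mathcal S=\mathcal S'+O(\epsilon M),\qquad\mathcal S'=\int_IF_*(\Phi(s))W(s)\rho(s)\,ds.$$
Note that $W$ is real and involves only frequencies $m$ with $K/4<|m|<4K$. Define $W_*(\Phi(s))=W(s)$ for $s\in I$, and $W_*=0$ outside $\Phi(I)$. Then
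$$\mathcal S'=\frac PK\int_0^1F_*(y)\sum_{l\in\Z}W_*(y+l)\,dy.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\mathcal S'|^2\le\frac{P^2}{K^2}\sum_{l\in\Z}\int_\R W_*(y)W_*(y+l)\,dy=\frac PK\sum_{|l|\le l_0}\int_{I_l}W(s)W(\psi_l(s))\rho(s)\,ds,
\end{equation}
where $I_l$ is the interval $\{s\in I\mid\Phi(s)+l\in\Phi(I)\}$.

By Parseval's identity, the integral with $l=0$ is $O(MK)$. For $l\ne0$ we expand both factors $W$ and apply Lemma \ref{lem:vdC} with $\varphi=m'\psi_l$, for each of the $O(K)$ frequencies $m'$ of the second factor. By Lemma \ref{lem:curv} we have $|\varphi''|\sim\Lambda_l:=K|l|/(NY)$. So the integral over $I_l$ is
$$\ll K\big(M\Lambda_l^{1/2}+\Lambda_l^{-1/2}+\log N\big).$$
Put $\Lambda=Kl_0/(NY)=4MK^2/(NPY)$. By \eqref{eq:P},
$$MK/N^2\ll\Lambda\ll\epsilon^{-2}MK/N^2.$$
We sum over $1\le|l|\le l_0$ in \eqref{eq:CS}; this range is empty if $l_0<1$. As $Pl_0=4MK$, the result is
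$$|\mathcal S'|^2\ll PM+MK\big(M\Lambda^{1/2}+\Lambda^{-1/2}+\log N\big),$$
and therefore
$$\frac{|\mathcal S'|^2}{M^2}\ll\frac PM+\frac1\epsilon\Big(\frac{K^3M}{N^2}\Big)^{1/2}+\frac{NK^{1/2}}{M^{3/2}}+\frac{K\log N}M.$$
By \eqref{eq:block} and \eqref{eq:K} we have $K^3M/N^2\le\epsilon^6$, so the second term is at most $\epsilon^2$. The other three are $O(N^{-1/20})$, and $N^{-1/20}\le\epsilon^2$. Hence $\mathcal S'\ll\epsilon M$.
\end{proof}

\section{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:compare}]
We take
$$\gamma_0=\frac13+\frac\eta4,\qquad\delta=\frac\eta2,$$
and assume that $\|f\|_{\infty,1}\le1$. For an interval $I'=[N_0,N_1)$ with integer endpoints, write
$$\Delta(I')=\sum_{n\in I'}f(pu(n^{1+\gamma}))-\int_{I'}f(pu(s^{1+\gamma}))\,ds.$$
Let $N$ be large, with $\epsilon,M,I$ as in \eqref{eq:block}. We first show that
\begin{equation}\label{eq:goal}
\Delta(I)\ll N^{-\delta}M\qquad\text{if $pa(N^{1+\gamma})$ is $\epsilon$-regular.}
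\end{equation}

Fix an even real smooth function $\omega_0$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $i\ge1$ put $\omega_i(\xi)=\omega_0(\xi)-\omega_0(2\xi)$. Let $\lambda_i=2^i/(4(1+\gamma)N^\gamma)$, and let $i_1=O(\log N)$ be the largest index with $\lambda_{i_1}\le\epsilon^{-1/2}$. For $0\le i\le i_1$ define
$$f_i(x)=\int_\R f(xu(t)a(\lambda_i))\hat\omega_i(t)\,dt,\qquad q_i=pa(1/\lambda_i),\qquad\phi_i(s)=\lambda_is^{1+\gamma}.$$
The function $t\mapsto f_i(q_iu(\lambda_it))$ is obtained from $t\mapsto f(pu(t))$ by the Fourier multiplier $\omega_i(\xi/\lambda_i)$. These multipliers add up to $\omega_0(\xi/\lambda_{i_1})$. Since $|Uf|\le1$, it follows that
\begin{equation}\label{eq:LP}
f(pu(s^{1+\gamma}))=\sum_{i=0}^{i_1}f_i(q_iu(\phi_i(s)))+O(\epsilon^{1/2}).
\end{equation}

The function $\tilde f(x)=f(xa(\lambda_i))$ satisfies $|\tilde f|\le1$, $|H\tilde f|\le1$ and $|V\tilde f|\le\lambda_i$. Differentiate $f_i(x)=\int\tilde f(xu(t))\hat\omega_i(t)\,dt$ using \eqref{eq:Ad}, and remove every term containing $U\tilde f$ by partial integration in $t$. This gives
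$$\|f_i\|_{\infty,1}\ll1+\lambda_i.$$
The numbers $K_i=\phi_i'(N)=2^i/4$ satisfy \eqref{eq:K}, because $K_i\le2\epsilon^{-1/2}N^\gamma\le2\epsilon^{-3/4}N^{1/3}$. Moreover, the point $q_ia(\phi_i(N))=pa(N^{1+\gamma})$ is $\epsilon$-regular for every $i$.

For $i=0$, apply Lemma \ref{lem:poisson} with $w_0$ equal to $1$ on $[-3,3]$ and supported in $(-4,4)$. Since $K_0=1/4$, we have $W=1$. So this term of \eqref{eq:LP} contributes $O(\epsilon M)$ to $\Delta(I)$.

For $i\ge1$, the function $f_i$ is $O(1+\lambda_i)$ times an admissible function, and Proposition \ref{prop:block} gives
$$\sum_{n\in I}f_i(q_iu(\phi_i(n)))\ll(1+\lambda_i)\epsilon M.$$
Also $\hat\omega_i$ is the derivative of a Schwartz function, so $t\mapsto f_i(q_iu(t))$ has a primitive of size $O(1)$. By partial integration, $\int_If_i(q_iu(\phi_i(s)))\,ds\ll1/K_i$. Summing over $i$, we get $\Delta(I)\ll(\epsilon\log N+\epsilon^{1/2})M$, which proves \eqref{eq:goal}.

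Next let $N_0$ be large. Call $N\in[N_0,2N_0]$ \emph{irregular} if $pa(N^{1+\gamma})$ is not $N^{-\eta}$-regular. Suppose that some $N'$ is irregular. Choose a representative $g$ of $p$, with bottom row $(c,d)$, such that $ga(N'^{1+\gamma})$ is reduced; its height exceeds $4$. As $N$ ranges over $[N_0,2N_0]$, the number $N^{1+\gamma}$ changes by a factor of at most $4$. Hence $ga(N^{1+\gamma})$ is reduced for all these $N$. Every irregular $N$ therefore satisfies
$$|cN^{1+\gamma}+d|<N_0^{-\eta}\big(|c|N^{1+\gamma}+|d|\big).$$
This forces $c\ne0$ and $N^{1+\gamma}=|d/c|(1+O(N_0^{-\eta}))$. So the irregular $N$ lie in an interval of length $O(N_0^{1-\eta})$.

Finally, for $N_0<N_1\le2N_0$, cut $[N_0,N_1)$ into consecutive blocks $I$ of the form \eqref{eq:block}, with a remainder of length $O(N_0^{1-9\eta})$. The blocks whose left endpoint is irregular have total length $O(N_0^{1-\eta})$. We estimate these blocks and the remainder trivially, and apply \eqref{eq:goal} to the others. This gives $\Delta([N_0,N_1))\ll N_0^{1-\delta}$. Summing over dyadic intervals proves the theorem.
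\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\gamma_0$ be as above, and suppose first that $f\in C_c^\infty(X)$. Put $\alpha=1/(1+\gamma)$, $T=N^{1+\gamma}$ and $S(t)=\int_0^t\big(f(pu(t'))-\int f\,d\mu\big)\,dt'$. A change of variables and partial integration give
\begin{equation}\label{eq:parts}
\frac1N\int_0^Nf(pu(s^{1+\gamma}))\,ds-\int f\,d\mu=\alpha\frac{S(T)}T+\frac{\alpha(1-\alpha)}{T^\alpha}\int_0^TS(t)t^{\alpha-2}dt.
\end{equation}
We have $|S(t)|\le2t\|f\|_{\infty,0}$, and $S(t)=o(t)$ as $t\to\infty$ by Theorem \ref{thm:DS}. So the right side tends to $0$, and Theorem \ref{thm:compare} gives the assertion for $f$. Since $\mu$ is a probability measure, convergence for all $f\in C_c^\infty(X)$ implies convergence for all bounded continuous $f$.
\end{proof}

\section{Further Discussions}
Theorem \ref{thm:compare} applies to periodic points as well. For such a point, the argument just given shows that $\{pu(n^{1+\gamma})\}$ is equidistributed in the closed orbit of $p$.

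Theorem \ref{thm:compare} also transfers any rate of equidistribution from the flow to the sparse orbit. Let $\dist(x)$ be the distance in $\Gamma\backslash\mathfrak H$ from the projection of $x$ to a fixed base point, and put $r(p,t)=te^{-\dist(pa(t))}$. Str\"ombergsson \cite{S} (see also \cite[Theorem 2.2]{Z}) proved that there is $s_0=s_0(\Gamma)\in(0,1/2]$ such that
$$\Big|\frac1t\int_0^tf(pu(t'))\,dt'-\int f\,d\mu\Big|\ll r(p,t)^{-s_0}\log^3(r(p,t)+2)\,\|f\|_{\infty,4}$$
whenever $t\ge10$ and $r(p,t)\ge1$. From this we obtain an estimate of the type proved by Streck \cite[Theorem 1]{St}, in our whole range of $\gamma$.

\begin{theorem}
For $0<\gamma<\gamma_0$, $p\in X$ and $f\in C^4(X)$ of finite norm,
$$\left|\frac1N\sum_{n=0}^{N-1}f(pu(n^{1+\gamma}))-\int f\,d\mu\right|\ll\big(N^{-\delta}+r(p,N^{1+\gamma})^{-s_0/2}\big)\|f\|_{\infty,4}.$$
\end{theorem}
\begin{proof}
In the notation of \eqref{eq:parts}, we have $S(t)\ll t\,r(p,t)^{-s_0/2}\|f\|_{\infty,4}$ for all $t>0$. Indeed, this is trivial if $t<10$ or $r(p,t)<1$, and otherwise it follows from Str\"ombergsson's estimate. The geodesic flow has unit speed, so $r(p,t)\ge(t/T)^2r(p,T)$ for $t\le T$. Since $\alpha>1/2\ge s_0$, the right side of \eqref{eq:parts} is $O(r(p,T)^{-s_0/2}\|f\|_{\infty,4})$. Now apply Theorem \ref{thm:compare}.
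\end{proof}

\end{document}
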